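\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\epsilon}
\newcommand{\ddc}{\mathrm{dd^c}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}

\title[Finiteness of Shimura varieties not of general type]{Almost all Shimura varieties of a given dimension are of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $D$ be a bounded symmetric domain and $\Gamma\subset\Aut(D)$ an arithmetic lattice. All our lattices are irreducible, and they may have torsion. We write $Y=\Gamma\backslash D$, and $Y^*$ for its Baily--Borel compactification. A variety is of general type if its smooth projective models are. We say that $Y$ has the \emph{Green--Griffiths--Lang property} if some proper Zariski closed subset of $Y^*$ contains the image of every non-constant holomorphic map $\CC\to Y^*$ and every subvariety of positive dimension which is not of general type. The purpose of this note is to prove:

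\begin{theorem}\label{main0}
Fix $D$. For all but finitely many conjugacy classes of congruence arithmetic lattices $\Gamma\subset\Aut(D)$, the variety $\Gamma\backslash D$ is of general type and has the Green--Griffiths--Lang property. If $D$ is irreducible of rank at least two, the congruence assumption can be dropped.
\end{theorem}

\noindent There are finitely many domains of each dimension. So in each dimension only finitely many congruence quotients are rational, uniruled, or of Kodaira dimension zero. Irreducibility is needed, as the products $X(1)\times X(N)$ show, and for the disc the congruence assumption is needed as well.

The theorem comes from two statements, neither of which assumes that $\Gamma$ is congruence. The first bounds the degree of the trace field, and leaves no exceptional subset.

\begin{theorem}\label{main1}
There is a number $d_D$ with the following property. If the trace field of an arithmetic lattice $\Gamma\subset\Aut(D)$ has degree at least $d_D$, then $\Gamma\backslash D$ is compact, all of its subvarieties are of general type, and every holomorphic map $\CC\to\Gamma\backslash D$ is constant.
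\end{theorem}

\noindent The second says that an exception to Theorem \ref{main0} has a definite share of its volume in the thin part. Let $Y_{\le R}$ be the image of the set of points moved a distance at most $R$ by some non-trivial element of $\Gamma$. Volumes are normalized in Section \ref{s:degree}.

\begin{theorem}\label{main2}
Given $D$ and $0<\delta<1$, there are $R,\eta>0$ such that the following holds. If $\Gamma\subset\Aut(D)$ is an arithmetic lattice and $\vol(Y_{\le R})\le\eta\vol(Y)$, then $Y$ has the Green--Griffiths--Lang property, and the canonical bundle of a smooth projective model of $Y$ has volume at least $(1-\delta)\vol(Y)$.
\end{theorem}

\noindent Theorem \ref{main0} is then deduced using the Benjamini--Schramm convergence theorems of \cite{FHR2} and \cite{7s}. Here are two classical cases.

\begin{corollary}\label{cor}
\begin{enumerate}
\item For each $g\ge2$, only finitely many subgroups of finite index in $\mathrm{Sp}_{2g}(\Z)$ give a Siegel modular variety which is not of general type.
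\item Up to scaling, there are only finitely many integral quadratic lattices $\Lambda$ of signature $(2,n)$, over all $n\ge3$, such that the modular variety of $\mathrm O^+(\Lambda)$ is not of general type.
\end{enumerate}
\end{corollary}

Let us recall what was known. For curves, Theorem \ref{main0} is the finiteness of congruence Fuchsian groups of genus at most one, see \cite{Thompson, LMR}. In higher dimensions the problem has been studied one family at a time, by estimating separately the obstructions from cusps, branch divisors and quotient singularities. Tsuyumine treated the Hilbert modular groups \cite{Tsuyumine}, Borisov proved part (1) of the corollary for $g=2$ \cite{Borisov}, and Gritsenko, Hulek and Sankaran treated the moduli spaces of polarized K3 surfaces \cite{GHS}. Ma proved part (2) for $n\ge21$ and $n=17$ \cite{Ma}; we use his theorem and supply the missing dimensions. Maeda has partial results for unitary groups \cite{Maeda}. As for hyperbolicity, Nadel and Brunebarbe studied the covers of high level of a fixed quotient \cite{Nadel, Brunebarbe}, and Rousseau and Touzet proved the Green--Griffiths--Lang conjecture for Hilbert modular varieties up to finitely many exceptions \cite{RT}. The proofs below apply to every domain and every trace field, and need no description of the singularities.

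We take our starting point from Fisher and Hurtado \cite{FH}. They bound the degree of the trace field of an arithmetic reflection group by comparing the Gauss--Bonnet area of a polygon with the area of the large balls provided by the following result of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR}. Here $G$ is the identity component of $\Aut(D)$ and $\rho$ is the distance in $D$.

\begin{lemma}[Arithmetic Margulis Lemma]\label{AML}
There is $\e=\e(D)>0$ such that, whenever $\Gamma\subset G$ is a cocompact arithmetic lattice with trace field of degree $d$ and $x\in D$, the elements $\gamma\in\Gamma$ with $\rho(x,\gamma x)\le\e d$ generate a virtually nilpotent group.
\end{lemma}

\noindent We give no explicit value for $d_D$ and no bound on the number of exceptions in Theorem \ref{main0}. Outside part (2) of the corollary, we also do not prove finiteness over all dimensions together.

The idea behind Theorem \ref{main1} is easiest to see when $D$ is the disc. If $Y$ is compact of genus $g$, with cone points of orders $e_1,\dots,e_s$, then $2g-2=\vol(Y)-\sum(1-1/e_i)$. Place a disc of radius $\e d/4$ at each cone point. The $e_i$ are at most polynomial in $d$, and Lemma \ref{AML} leads to a polynomial bound on the overlaps of these discs, while their areas are exponential in $d$. So $s$ is negligible compared to $\vol(Y)$, and $g\ge2$. In higher dimensions we replace the discs by a function with logarithmic poles along the fixed sets of all elements of $\Gamma$. The same contest between polynomial and exponential growth shows that this function is almost plurisubharmonic.

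\noindent
{\bf Remark:} Theorem \ref{main2} is a complex counterpart of Raimbault's theorem that a hyperbolic Coxeter polytope has a definite share of its volume in the thin part \cite{Raimbault}, and we combine it with Benjamini--Schramm convergence as he does. Together with the full strength of \cite{FHR2}, whose large degree case also rests on Lemma \ref{AML}, it implies Theorem \ref{main0} by itself. It does not imply Theorem \ref{main1}.

\section{Proof of Theorem \ref{main1}}\label{s:degree}

We realize $D$ as a circular domain in $\CC^n$, so that the stabilizer of the origin acts linearly. Let $K(x,y)$ be the Bergman kernel, let $\ddc=\frac{i}{2\pi}\partial\bar\partial$, and put $\omega=\ddc\log K(x,x)$. Volumes are integrals of $\omega^n$. The distance $\rho$ comes from the Killing form, whose metric is a constant multiple of that of $\omega$. The letter $C$ denotes constants depending only on $D$, while $C_\Gamma$ may also depend on $\Gamma$ and on the choices made for it.

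\begin{definition}
A lattice $\Gamma\subset\Aut(D)$ is \emph{arithmetic} if $\Gamma^\circ=\Gamma\cap G$ is an irreducible arithmetic lattice. Thus there are a totally real field $k$, the trace field, and an absolutely simple adjoint $k$-group $\mathbf G$, such that $G$ is the identity component of the product of the non-compact groups $\mathbf G(k_v)$, $v\mid\infty$, and $\Gamma^\circ$ is an arithmetic subgroup of $\mathbf G(k)$. We call $\Gamma$ \emph{congruence} if it contains the image of a congruence subgroup of the simply connected cover of $\mathbf G$.
\end{definition}

The bisectional curvature of $D$ is non-positive, and its holomorphic sectional curvature is at most a negative constant. Both decrease on complex submanifolds. Hence there is $\kappa=\kappa(D)>0$ such that on any complex submanifold of dimension $p\ge1$, the density $h$ of $\omega^p$ in local holomorphic coordinates satisfies
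\begin{equation}\label{ricci}
\ddc\log h\ge\kappa\,\omega .
\end{equation}

Four known results will be needed.

\begin{theorem}[Boucksom \cite{Boucksom}]\label{big}
A line bundle on a projective manifold is big if it has a singular metric whose curvature is a positive current which is smooth and strictly positive on a non-empty open set.
\end{theorem}

\begin{theorem}[Ahlfors, see {\cite[\S3]{Demailly}}]\label{ahlfors}
If $c>0$, no subharmonic function $v\not\equiv-\infty$ on $\CC$ satisfies $\Delta v\ge ce^v$ in the sense of distributions.
\end{theorem}

\begin{theorem}[Dobrowolski \cite{Dobrowolski}, in a weak form]\label{dobro}
There is $c>0$ such that a non-zero algebraic integer of degree $q$ is either a root of unity or has a conjugate of modulus at least $1+cq^{-2}$.
\end{theorem}

\begin{theorem}[Mal'cev, Platonov, see {\cite[Chapters 3 and 10]{Wehrfritz}}]\label{triang}
A virtually solvable subgroup of $\mathrm{GL}_N(\CC)$ has a triangularizable subgroup whose index is bounded in terms of $N$.
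\end{theorem}

Both Theorem \ref{main1} and Theorem \ref{main2} go through the next criterion. This use of a conformal change of the Bergman metric is standard, compare \cite{Nadel, RT, CRT}.

\begin{proposition}\label{criterion}
Let $U$ be a smooth locally closed algebraic subset of a projective space with Fubini--Study form $\sigma$. Suppose $U$ carries a K\"ahler form $\omega$ for which it is locally isomorphic to a complex submanifold of $(D,\omega)$. Let $\varphi$ be a smooth function on $U$, bounded above, such that
$$\ddc\varphi\ge-\frac{\kappa}{2n}\,\omega\qquad\text{and}\qquad e^{\varphi}\omega\le\mathrm{const}\cdot\sigma .$$
Then every subvariety of $\overline U$ of positive dimension which meets $U$ is of general type, and every holomorphic map $\CC\to\overline U$ whose image meets $U$ is constant.
\end{proposition}

\begin{proof}
Let $Z$ be a resolution of such a subvariety, of dimension $p\le n$. On a dense Zariski open subset of $Z$, the form $(e^\varphi\omega)^p$ is a smooth positive volume form. By \eqref{ricci}, the logarithm $v$ of its density in a chart of $Z$ satisfies $\ddc v\ge\frac\kappa2\omega$ there. Since $\sigma$ pulls back to a smooth form on $Z$, the function $v$ is locally bounded above on the whole chart, and so extends to a plurisubharmonic function. These functions are the local weights of a singular metric on $K_Z$, and Theorem \ref{big} applies.

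Let $f:\CC\to\overline U$ be non-constant and meet $U$. Outside a closed discrete set, $f$ is an immersion into $U$, and we write $f^*(e^\varphi\omega)=e^v\ddc|z|^2$. There we have $\ddc v\ge\frac\kappa2f^*\omega\ge ce^v\ddc|z|^2$ for some $c>0$, because $\varphi$ is bounded above. Again $v$ is locally bounded above on $\CC$. So it extends to a subharmonic function satisfying the same inequality, contrary to Theorem \ref{ahlfors}.
\end{proof}

The function $\varphi$ will be built from the following lemma. Potentials of this kind around the diagonal of the bidisc were used by Hwang and To \cite{HT}, and by Bakker and Tsimerman to bound ramification \cite{BT}.

\begin{lemma}\label{maintool}
There is $c=c(D)>0$ such that for every $R\ge2$ there is a smooth function $g_R:(0,\infty)\to(-\infty,0]$ with the following properties:
\begin{enumerate}
\item $g_R(t)=\log\tanh(ct/2)$ for $t\le R-1$, and $g_R(t)=0$ for $t\ge R$.
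\item For every $\gamma\in\Aut(D)$, on the set where $\gamma x\ne x$ we have
$$\ddc\, g_R(\rho(x,\gamma x))\ge-Ce^{-cR}\omega .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the Cartan decomposition at a point of $D$. The complex structure on $\mathfrak p$ is $J=\mathrm{ad}(Z_0)$ with $Z_0$ central in $\mathfrak k$. For $W,T\in\mathfrak p$, invariance of the Killing form gives $|\langle W,JT\rangle|\le|Z_0|\,|[W,T]|$, and the curvature tensor satisfies $-\langle \mathcal R(W,T)T,W\rangle=|[W,T]|^2$. So with $c=1/(2|Z_0|)$,
\begin{equation}\label{curv}
-\langle \mathcal R(W,T)T,W\rangle\ge4c^2\langle W,JT\rangle^2 .
\end{equation}

Let $V=(V_1,V_2)$ be tangent to $D\times D$ at $(x,y)$, where $x\neq y$. Let $T$ be the unit tangent of the geodesic from $x$ to $y$, let $W$ be the Jacobi field along it with end values $V_1,V_2$, and put $a=\langle W,JT\rangle$. The field $JT$ is parallel and orthogonal to $T$, and $a(\rho)-a(0)=-\dd\rho(JV)$. The second variation formula and \eqref{curv} give
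$$\Hess\rho\,(V,V)\ge\int_0^\rho\big(a'^2+4c^2a^2\big)\,\dd t\ge c\coth(c\rho)\,\dd\rho(JV)^2 .$$
The last inequality holds because, for a given value of $a(\rho)-a(0)$, the integral is minimized by a multiple of $\sinh(2c(t-\rho/2))$. We add the same inequality for $JV$. For any smooth $g$ with $g'\ge0$ we obtain
$$\Hess(g\circ\rho)(V,V)+\Hess(g\circ\rho)(JV,JV)\ge\big(g''+c\coth(c\rho)g'\big)\big(\dd\rho(V)^2+\dd\rho(JV)^2\big).$$
As $D\times D$ is K\"ahler, the left side is a fixed positive multiple of the Levi form of $g\circ\rho$.

The function $g(t)=\log\tanh(ct/2)$ is negative and increasing, and it solves $g''+c\coth(ct)g'=0$. Fix a smooth non-increasing $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$, and set $g_R(t)=\chi(t-R)g(t)$. Then $g_R'\ge0$, and $|g_R''|\le Ce^{-cR}$ on $[R-1,R]$. So the Levi form of $g_R\circ\rho$ is at least $-Ce^{-cR}$ times the product metric. Pulling back by the holomorphic map $x\mapsto(x,\gamma x)$ proves (2).
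\end{proof}

From now on in this section, $\Gamma$ is arithmetic with trace field of degree $d$, and $d$ is large in terms of $D$. In particular some $\mathbf G(k_v)$ is compact, so $Y$ is compact and all elements of $\Gamma^\circ$ are semisimple. We set
$$R=\e d/2\qquad\text{and}\qquad N=\dim G .$$
As in \cite{FHR}, we combine Lemma \ref{AML} with Dobrowolski's bound.

\begin{proposition}\label{count}
For every $x\in D$, the set $S=\{\gamma\in\Gamma:\rho(x,\gamma x)\le R\}$ has at most $Cd^{7N}$ elements.
\end{proposition}

\begin{proof}
We first claim that for $\gamma\in\Gamma^\circ\setminus\{1\}$, some eigenvalue $\lambda$ of $\Ad\gamma$ on $\mathfrak g_\CC$ satisfies $|\lambda-1|\ge d^{-3}$. Regard the Lie algebra of $\mathbf G$ as a rational vector space, of dimension at most $Nd$. The characteristic polynomial of $\gamma$ on it has integer coefficients, and each root is an eigenvalue on $\mathfrak g_\CC$ or has modulus one. Since $\gamma$ is semisimple, it has an eigenvalue $\lambda\ne1$ on $\mathfrak g_\CC$. If $\lambda$ is a root of unity, its order is at most $2(Nd)^2$ and the claim follows. Otherwise Theorem \ref{dobro} gives a conjugate of modulus at least $1+d^{-3}$, which must again be an eigenvalue on $\mathfrak g_\CC$.

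By Lemma \ref{AML}, the elements of $\Gamma^\circ$ moving $x$ by at most $2R$ generate a virtually nilpotent group $H$. By Theorem \ref{triang}, a subgroup $H_0\subset H$ of index at most $C$ is triangular in some basis of $\mathfrak g_\CC$. If $\gamma,\gamma'\in S$ lie in the same component of $\Aut(D)$, then $\gamma^{-1}\gamma'\in H$. So $S$ meets at most $C$ left cosets of $H_0$, and it is enough to count the elements of $H_0$ moving $x$ by at most $2R$.

The diagonal entries define a homomorphism $H_0\to(\CC^*)^N$. The entries of the elements in question satisfy $\big|\log|\lambda|\big|\le Cd$. By the claim, distinct elements have images at distance at least $d^{-3}/2$ in the flat invariant metric of $(\CC^*)^N$. There is room for at most $Cd^{7N}$ such points.
\end{proof}

\begin{definition}
For $x\in D$, with stabilizer $\Gamma_x$, let
$$\varphi(x)=4\sum_{\gamma\in\Gamma\setminus\Gamma_x}g_R(\rho(x,\gamma x)).$$
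\end{definition}

This function is $\Gamma$-invariant and non-positive. Embed $Y$ in a projective space, and let $\sigma$ denote the Fubini--Study form and also its pullback to $D$.

\begin{proposition}\label{bounded}
If $v$ is a tangent vector at $x\in D$ fixed by $\Gamma_x$, then
$$e^{\varphi(x)}|v|_\omega^2\le C_\Gamma|v|_\sigma^2 .$$
\end{proposition}

\begin{proof}
By compactness of $Y$ we may work near one point, and after conjugation we take it to be the origin. Its stabilizer $H$ is finite and linear, and contains $\Gamma_x$ for $x$ near $0$. For $u\in\CC^n\setminus\{0\}$ let $\ell_u(y)=\langle y,u\rangle/|u|$, using the standard Hermitian product. Assuming $v\neq0$, consider the polynomials
$$q(y)=\ell_v(y-x)\prod_{\gamma\in H\setminus\Gamma_x}\ell_{x-\gamma x}(y-\gamma x)^2,\qquad p=\sum_{\gamma\in H}q\circ\gamma .$$
The differential of $q$ vanishes at all points of $Hx$ other than $x$. Since $\Gamma_x$ fixes $v$,
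$$\dd p_x(v)=|\Gamma_x|\,|v|\prod_{\gamma\in H\setminus\Gamma_x}|x-\gamma x|^2 .$$
All terms of $\varphi$ are non-positive, so Lemma \ref{maintool}(1) gives $e^{\varphi(x)}|v|^2_\omega\le C_\Gamma|\dd p_x(v)|^2$.

As $x$ and $v$ vary, $p$ stays in a bounded subset of a finite-dimensional space of $H$-invariant polynomials. Each element of a basis of this space is a holomorphic function on $Y$ near the image of $0$, and so extends locally to the ambient projective space. Hence $|\dd p_x(v)|\le C_\Gamma|v|_\sigma$ for $x$ near $0$.
\end{proof}

It remains to put the estimates together. For a finite subgroup $H\subset\Gamma$, let $D_H$ be the set of points with stabilizer exactly $H$. It is open in the fixed set of $H$, which is a complex submanifold. The images of these fixed sets in $Y$ are closed analytic, hence algebraic. So the images $Y_H$ of the sets $D_H$ form a finite partition of $Y$ into locally closed algebraic subsets. Linearizing the action of $H$ shows that $D_H\to Y_H$ is a local isomorphism.

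On $D_H$ the function $\varphi$ is smooth, and Lemma \ref{maintool} and Proposition \ref{count} give
$$\ddc\varphi\ge-Cd^{7N}e^{-c\e d/2}\,\omega\ge-\frac{\kappa}{2n}\,\omega$$
once $d$ exceeds a constant $d_D$. By Proposition \ref{bounded}, we can apply Proposition \ref{criterion} to every $Y_H$. Any subvariety of $Y$, and in particular the Zariski closure of the image of a holomorphic map $\CC\to Y$, has a dense open subset inside one $Y_H$. This proves Theorem \ref{main1}.

\section{Proof of Theorem \ref{main2}}\label{s:thin}

Now $\Gamma$ is any arithmetic lattice in $\Aut(D)$, and $Y$ may have cusps. This time $\varphi$ will come from the Jacobians of automorphic forms. They vanish where we need them to, and a volume computation on the thick part will show that we can ask for much more vanishing at little cost.

\begin{definition}
An \emph{automorphic form of weight $l$} is a $\Gamma$-invariant holomorphic section $f(z)(\dd z_1\wedge\dots\wedge\dd z_n)^{l}$ of $K_D^{l}$. Its pointwise norm is given by $\|f\|^2=|f(x)|^2K(x,x)^{-l}$, and $f$ is \emph{bounded} if $\|f\|$ is.
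\end{definition}

\begin{theorem}[Baily--Borel \cite{BB}, Mumford \cite{Mumford}]\label{BBM}
The variety $Y^*$ is normal and projective. For some $m\ge1$, the bundle $K_D^m$ descends to $Y$ and extends to a very ample line bundle $L$ on $Y^*$, of degree $m^n\vol(Y)$. If $n\ge2$, then $Y^*\setminus Y$ has codimension at least two. If $n=1$, then $L$ is generated at a cusp by $(\dd q/q)^m$, where $q$ is a local parameter.
\end{theorem}

\noindent This is often stated for neat lattices in $G$. The general case follows by choosing a neat normal subgroup of finite index and dividing by a finite group.

\begin{proposition}\label{generators}
If $s_0,\dots,s_r$ is a basis of $H^0(Y^*,L)$, then $\max_i\|s_i\|$ is bounded below on $Y$ by a positive constant. Every bounded automorphic form of weight $lm$ extends to a section of $L^{\otimes l}$.
\end{proposition}

\begin{proof}
Where $s_i\ne0$, the function $-\log\|s_i\|^2$ is a potential for $m\omega$, so it is plurisubharmonic. If $n\ge2$, it is therefore locally bounded above near each boundary point at which $s_i$ does not vanish, by the Grauert--Remmert extension theorem on normal spaces. If $n=1$, the same holds because $\|\dd q/q\|\to\infty$ at the cusp. Compactness of $Y^*$ gives the first assertion. The second follows from the first and Riemann's extension theorem.
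\end{proof}

Let $\mathcal V$ be the space of bounded automorphic forms of weight $2$, with the $L^2$ inner product over $Y$. It is finite-dimensional, since multiplication by the $(m-1)$st power of a non-zero element embeds it in $H^0(Y^*,L^{\otimes2})$. Choose an orthonormal basis $(f_i)$ and put
$$B(x,y)=\sum_if_i(x)\overline{f_i(y)},\qquad b=\sum_i\|f_i\|^2,\qquad\beta=\ddc\log B(x,x).$$
Thus $\beta$ is the pullback of a Fubini--Study form under the rational map from $Y^*$ defined by $\mathcal V$.

\begin{definition}
Let $\partial_0$ be the identity and $\partial_1,\dots,\partial_n$ the coordinate derivatives. For a set $I$ of $n+1$ indices, let $J_I=\det(\partial_af_i)_{0\le a\le n,\ i\in I}$. We put
$$w=2n+3\qquad\text{and}\qquad\mathcal J=\sum_I\|J_I\|^2 .$$
\end{definition}

If $I=\{i_0,\dots,i_n\}$, then $J_I$ is $f_{i_0}^{n+1}$ times the Jacobian determinant of the invariant functions $f_{i_a}/f_{i_0}$. So $J_I$ is an automorphic form of weight $w$. The Cauchy--Binet formula gives, on the diagonal,
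\begin{equation}\label{binet}
\sum_I|J_I|^2=\det\big(\partial_a\bar\partial_{a'}B\big)_{0\le a,a'\le n}=B^{n+1}\det\big(\partial_a\bar\partial_{a'}\log B\big)_{1\le a,a'\le n},
\end{equation}
the last expression being valid where $B\neq0$.

\begin{proposition}\label{jacobian}
The function $\mathcal J$ is bounded, and where $b\ne0$ we have
$$\mathcal J\omega\le C_\Gamma\,\beta\qquad\text{and}\qquad\mathcal J\omega^n\le C_\Gamma\,\beta^n .$$
\end{proposition}

\begin{proof}
Let $0\le\mu_1\le\dots\le\mu_n$ be the eigenvalues of $\beta$ with respect to $\omega$. By homogeneity $\omega^n$ is a constant multiple of $K(x,x)$ times Lebesgue measure, so \eqref{binet} reads
$$\mathcal J=Cb^{n+1}\mu_1\cdots\mu_n .$$
The function $b$ is bounded, which gives the second inequality. Move the point under consideration to the origin by an automorphism, which does not change the suprema of the $\|f_i\|$. We have $B\cdot i\partial\bar\partial\log B\le\sum i\,\partial f_j\wedge\overline{\partial f_j}$, so Cauchy's estimates give $b\mu_n\le C_\Gamma$. Hence $\mathcal J\le C_\Gamma b^2\mu_1$. The right side is bounded, and it is also at most $C_\Gamma\mu_1$.
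\end{proof}

Next we compare $B$ with the kernel of $D$, by the classical method of Poincar\'e series.

\begin{proposition}\label{thick}
For each $\theta>0$ there is $R=R(D,\theta)$ such that, above $Y\setminus Y_{\le R}$, we have $\mathcal J>0$ and
$$\ddc\log\sum_I|J_I|^2\ge(1-\theta)\,w\,\omega .$$
\end{proposition}

\begin{proof}
The function $\nu(x,y)=|K(x,y)|^2/(K(x,x)K(y,y))$ is symmetric and invariant. It is integrable in $y$ with respect to $\omega^n$, by the reproducing property of $K$. For fixed $x$ it is the squared norm of a holomorphic section of $K_D$, so for $r>0$
\begin{equation}\label{submean}
\nu(x,y)\le C(r)\int_{\rho(y,\cdot)<r}\nu(x,\cdot)\,\omega^n .
\end{equation}
Let $j(\gamma,x)$ be the Jacobian determinant of $\gamma$ and put
$$P_y(x)=\sum_{\gamma\in\Gamma}K(\gamma x,y)^2j(\gamma,x)^2 .$$
The term of index $\gamma$ has norm $K(y,y)\nu(x,\gamma^{-1}y)$. The orbit of $y$ is uniformly separated and its stabilizer is finite, so \eqref{submean} shows that $P_y\in\mathcal V$.

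There is $c_0=c_0(D)>0$ such that every bounded holomorphic section $f$ of $K_D^2$ satisfies $f(y)=c_0\int_D\langle f,K(\cdot,y)^2\rangle\,\omega^n$, with absolute convergence. Indeed, by homogeneity we may take $y=0$. Then $K(\cdot,0)$ is constant, and the formula is the mean value property on circles. Unfolding, $c_0P_y$ represents evaluation at $y$ on $\mathcal V$. Thus $B(x,y)=c_0P_y(x)$.

Take a point above $Y\setminus Y_{\le R}$ and conjugate $\Gamma$ so that it is the origin. If $x$ and $y$ are within distance $1$ of the origin, the points $\gamma x$ with $\gamma\ne1$ are at distance at least $R-2$ from $y$ and from each other. So for $R\geq4$,
$$\sum_{\gamma\ne1}\nu(y,\gamma x)\le C\int_{\rho(y,\cdot)\ge R-3}\nu(y,\cdot)\,\omega^n .$$
The right side depends only on $R$ and tends to zero. Hence $B-c_0K^2\to0$ as $R\to\infty$, uniformly near $(0,0)$ and uniformly in $\Gamma$. This difference is holomorphic in $(x,\bar y)$, so its derivatives tend to zero too. If $B$ is replaced by $c_0K^2$ in \eqref{binet}, the result is a positive constant times $K(x,x)^w$. The proposition follows.
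\end{proof}

The last ingredient is a count of sections. We use additive notation for line bundles, and write $(P^n)$ for the top self-intersection.

\begin{lemma}\label{amplify}
Let $X$ be a projective manifold of dimension $n$. Let $P$ and $A$ be globally generated line bundles and $E$ an effective divisor, with $P=A+E$. If $(A^n)\ge(1-\tau)(P^n)$, then for every integer $t\ge1$, as $l\to\infty$,
$$h^0(X,lP-tlE)\ge(1-t^n\tau)(P^n)\frac{l^n}{n!}-O(l^{n-1}).$$
\end{lemma}

\begin{proof}
Asymptotic Riemann--Roch for nef line bundles gives
$$h^0(X,lA)=(A^n)\frac{l^n}{n!}+O(l^{n-1}),\qquad h^0(E,iA)=(A^{n-1}\cdot E)\frac{i^{n-1}}{(n-1)!}+O(i^{n-2}).$$
For $i\ge l$ we have $lP-iE=iA-(i-l)P$. A general section of $P$ is not a zero divisor on the scheme $E$, so
$$h^0(X,lP-iE)-h^0(X,lP-(i+1)E)\le h^0(E,lP-iE)\le h^0(E,iA).$$
Summing over $l\le i<tl$, we get
$$h^0(X,lP-tlE)\ge\Big((A^n)-(t^n-1)(A^{n-1}\cdot E)\Big)\frac{l^n}{n!}-O(l^{n-1}).$$
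Since $A$ and $P$ are nef and $E$ is effective, the numbers $(A^{n-i}\cdot P^i)$ increase with $i$. Therefore $(A^{n-1}\cdot E)\le(P^n)-(A^n)\le\tau(P^n)$, which gives the lemma.
\end{proof}

We turn to Theorem \ref{main2}. Fix an integer $t_0\ge\max(w,2nw/\kappa)$ and put $\tau=\delta t_0^{-n}$. Choose $\theta,\eta\in(0,1)$ with $(1-\theta)^n(1-\eta)\ge1-\tau$, and let $R$ be given by Proposition \ref{thick}. Assume that $\vol(Y_{\le R})\le\eta\vol(Y)$. In particular the $J_I$ are not all zero.

By Propositions \ref{jacobian} and \ref{generators}, the monomials of degree $m$ in the $J_I$ are sections of $L^{\otimes w}$. Choose a projective resolution $X\to Y^*$ on which their base ideal becomes the ideal of a divisor $E$, and on which the map defined by $\mathcal V$ is a morphism. Then $\beta$ is a smooth form on $X$. Let $P$ be the pullback of $L^{\otimes w}$. The monomials generate $A=P-E$. After scaling them by square roots of multinomial coefficients, we see that $c_1(A)$ is represented by a smooth semipositive form which equals $m\,\ddc\log\sum|J_I|^2$ on a dense Zariski open set. Integrating its top power over the thick part alone gives
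$$(A^n)\ge(1-\theta)^n(mw)^n(1-\eta)\vol(Y)\ge(1-\tau)(P^n).$$
So Lemma \ref{amplify} applies.

A section $F$ of $lP-tlE$ is an automorphic form of weight $lmw$. For $s_i$ as in Proposition \ref{generators}, the product $Fs_i^{(t-1)lw}$ is a section of $tlP-tlE=tlA$. This bundle is generated by the monomials of degree $tlm$ in the $J_I$, so $\|Fs_i^{(t-1)lw}\|^2\le C_\Gamma\mathcal J^{tlm}$ by compactness of $X$. Taking the maximum over $i$, we obtain
\begin{equation}\label{vanish}
\|F\|^{2/(tlm)}\le C_\Gamma\,\mathcal J .
\end{equation}
We use this for two values of $t$.

\textbf{Case 1:} $t=w$. On a dense Zariski open subset of $X$, the form $F$ is a section of $lmwK_X$. The associated volume form is a constant times $\|F\|^{2/(lmw)}\omega^n$. By \eqref{vanish} and Proposition \ref{jacobian} it is at most $C_\Gamma\beta^n$, so it is bounded, and $F$ extends to a regular pluricanonical form on $X$. By Lemma \ref{amplify}, the volume of $K_X$ is at least
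$$(1-w^n\tau)(mw)^{-n}(P^n)\ge(1-\delta)\vol(Y).$$

\textbf{Case 2:} $t=t_0$. Since $t_0^n\tau<1$, Lemma \ref{amplify} gives a non-zero $F$ for some $l$. Let $U\subset Y$ be a dense Zariski open set over which $\Gamma$ acts freely, $F$ and $b$ do not vanish, and $X\to Y^*$ is an isomorphism. On $U$ put
$$\varphi=\frac1{t_0lm}\log\|F\|^2 .$$
Then $\ddc\varphi=-(w/t_0)\,\omega\ge-\frac{\kappa}{2n}\omega$. By \eqref{vanish} and Proposition \ref{jacobian}, $\varphi$ is bounded above and $e^\varphi\omega\le C_\Gamma\beta$. As $\beta$ is smooth on $X$, Proposition \ref{criterion} applies to $U\subset X$, for any projective embedding of $X$. A subvariety of $Y^*$ meeting $U$ is birational to its strict transform, and a holomorphic map $\CC\to Y^*$ meeting $U$ lifts to $X$. So the Green--Griffiths--Lang property holds with exceptional set $Y^*\setminus U$. This proves Theorem \ref{main2}.

\section{Proof of Theorem \ref{main0}}

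We use the following result, which allows torsion.

\begin{theorem}[{\cite[Theorem A]{FHR2}, \cite[Theorem 1.5]{7s}}]\label{BS}
Let $\Gamma_i\subset G$ be pairwise non-conjugate irreducible lattices. Suppose that they are congruence arithmetic lattices, or that $G$ is simple of real rank at least two. Then for every $R>0$,
\begin{equation}\label{bs}
\vol\big((\Gamma_i\backslash D)_{\le R}\big)/\vol(\Gamma_i\backslash D)\longrightarrow0 .
\end{equation}
\end{theorem}

Suppose that $\Gamma_i\subset\Aut(D)$ are infinitely many pairwise non-conjugate exceptions to Theorem \ref{main0}. They are arithmetic, by assumption or by Margulis' arithmeticity theorem. By Theorem \ref{main1} their trace fields have bounded degree, so we need Theorem \ref{BS} only in that case. A lattice has finite index in its normalizer. Passing to a subsequence, we may therefore assume that the $\Gamma_i^\circ$ are pairwise non-conjugate, and so satisfy \eqref{bs}.

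We check that the $\Gamma_i$ satisfy \eqref{bs} as well. This amounts to saying that every limit $H$ of the associated invariant random subgroups of $\Aut(D)$ is trivial \cite[\S3]{7s}. Since $G$ is open in $\Aut(D)$, we know that $H\cap G$ is almost surely trivial, so $|H|\le[\Aut(D):G]$. The expected counting measure of $H$ is then a finite conjugation-invariant measure on $\Aut(D)\subset\mathrm{GL}(\mathfrak g)$. Conjugation by a unipotent one-parameter subgroup has polynomial orbits, so by Poincar\'e recurrence it fixes the support of this measure pointwise. Such subgroups generate $G$, whose centralizer in $\Aut(D)$ is trivial. Hence $H$ is trivial.

Theorem \ref{main2}, with $\delta=1/2$, now applies to $\Gamma_i$ for large $i$. This contradiction proves Theorem \ref{main0}.

\begin{proof}[Proof of Corollary \ref{cor}]
In (1), Theorem \ref{main0} bounds the covolume, and hence the index. A finitely generated group has finitely many subgroups of bounded index.

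For (2), Ma proved that up to scaling there are finitely many such $\Lambda$ with $n\ge21$ \cite{Ma}. So we may fix $n$. We have $\Aut(D)=\mathrm O^+(2,n)/\{\pm1\}$, so by Theorem \ref{main0} the groups $\mathrm O^+(\Lambda)$ in question fall into finitely many conjugacy classes in $\mathrm O^+(2,n)$. Such a group acts absolutely irreducibly, so its rational span is $\mathrm{End}(\Lambda\otimes\Q)$. It therefore determines $\Lambda\otimes\Q$ up to a real scalar. By the Jordan--Zassenhaus theorem, it preserves only finitely many lattices in $\Lambda\otimes\Q$ up to scaling.
\end{proof}

\begin{thebibliography}{99}

\bibitem{7s} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, \emph{On the growth of $L^2$-invariants for sequences of lattices in Lie groups}, Ann. of Math. 185 (2017).

\bibitem{BB} W. Baily, A. Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966).

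\bibitem{BT} B. Bakker, J. Tsimerman, \emph{$p$-torsion monodromy representations of elliptic curves over geometric function fields}, Ann. of Math. 184 (2016).

\bibitem{Borisov} L. Borisov, \emph{A finiteness theorem for subgroups of $\mathrm{Sp}(4,\Z)$}, J. Math. Sci. 94 (1999).

\bibitem{Boucksom} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem{Brunebarbe} Y. Brunebarbe, \emph{A strong hyperbolicity property of locally symmetric varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{CRT} B. Cadorel, E. Rousseau, B. Taji, \emph{Hyperbolicity of singular spaces}, J. \'Ec. polytech. Math. 6 (2019).

\bibitem{Demailly} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{Dobrowolski} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

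\bibitem{FH} D. Fisher, S. Hurtado, \emph{A new proof of finiteness of maximal arithmetic reflection groups}, arXiv (2022).

\bibitem{FHR} M. Fr\k{a}czyk, S. Hurtado, J. Raimbault, \emph{Topological complexity of arithmetic locally symmetric spaces}, arXiv (2022).

\bibitem{FHR2} M. Fr\k{a}czyk, S. Hurtado, J. Raimbault, \emph{Benjamini--Schramm convergence of arithmetic locally symmetric spaces}, arXiv:2602.01784.

\bibitem{GHS} V. Gritsenko, K. Hulek, G. Sankaran, \emph{The Kodaira dimension of the moduli of K3 surfaces}, Invent. Math. 169 (2007).

\bibitem{HT} J.-M. Hwang, W.-K. To, \emph{Injectivity radius and gonality of a compact Riemann surface}, Amer. J. Math. 134 (2012).

\bibitem{LMR} D. Long, C. Maclachlan, A. Reid, \emph{Arithmetic Fuchsian groups of genus zero}, Pure Appl. Math. Q. 2 (2006).

\bibitem{Ma} S. Ma, \emph{On the Kodaira dimension of orthogonal modular varieties}, Invent. Math. 212 (2018).

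\bibitem{Maeda} Y. Maeda, \emph{Reflective obstructions of unitary modular varieties}, J. Algebra (2024).

\bibitem{Mumford} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).

\bibitem{Nadel} A. Nadel, \emph{The nonexistence of certain level structures on abelian varieties over complex function fields}, Ann. of Math. 129 (1989).

\bibitem{Raimbault} J. Raimbault, \emph{Coxeter polytopes and Benjamini--Schramm convergence}, arXiv:2209.03002.

\bibitem{RT} E. Rousseau, F. Touzet, \emph{Curves in Hilbert modular varieties}, Asian J. Math. 22 (2018).

\bibitem{Thompson} J. G. Thompson, \emph{A finiteness theorem for subgroups of $\mathrm{PSL}(2,\mathbb R)$ which are commensurable with $\mathrm{PSL}(2,\Z)$}, Proc. Sympos. Pure Math. 37 (1980).

\bibitem{Tsuyumine} S. Tsuyumine, \emph{On the Kodaira dimensions of Hilbert modular varieties}, Invent. Math. 80 (1985).

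\bibitem{Wehrfritz} B. A. F. Wehrfritz, \emph{Infinite linear groups}, Springer, 1973.

\end{thebibliography}

\end{document}
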